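# Unboundedly Many Mutually Unbiased Bases in Twice-Odd Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, the maximum number $\mu(d)$ of mutually unbiased bases (MUBs) of $\mathbb C^d$ is studied. For $d\equiv2\pmod 4$ the known constructions give three bases, and it has been an open problem whether any such dimension admits a fourth. It is shown that $\mu$ is unbounded on these dimensions, and in fact on every arithmetic progression. More precisely, for every prime $q$ and every $k$ there is an $r$ such that every multiple of $q^r$ admits $k$ MUBs. For fixed $m$ and $q$ and all large $d=mq^r$, the bound $\mu(d)\ge2^{\frac13(\log_2d)^{1/3}}$ is obtained. First, unitary elements of weight $m$ times a power of $q$ are constructed in an algebra generated by commuting symbols of order $q$. These are then converted into a pair of unbiased bases with a special sparsity pattern. Finally, copies of this pair are composed along a binary tree to produce any number of MUBs.

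## I. Introduction

Two orthonormal bases of $\mathbb C^d$ are *unbiased* if $|\mathbf u^H\mathbf v|^2=1/d$ for every $\mathbf u$ in the first and every $\mathbf v$ in the second. Families of mutually unbiased bases (MUBs) serve as optimal measurements in quantum state determination and as signal sets of low correlation. For $d\ge2$, let $\mu(d)$ be the largest size of such a family. It is known [2]–[5] that

$$\mu(p^e)=p^e+1\ \text{ for prime powers }p^e,\qquad \mu(d_1d_2)\ge\min\{\mu(d_1),\mu(d_2)\}.\tag{1}$$

The resulting lower bound is governed by the smallest prime power in the factorization of $d$. Wocjan and Beth [6] improved it in square dimensions by means of orthogonal Latin squares. However, if a prime $p$ divides $d$ exactly once, every product of these constructions gives at most $p+1$ bases. In particular, they give only three bases for $d\equiv2\pmod4$. Three is also the limit in these dimensions for bases arising from nice error bases [7], and for product bases with a two-dimensional factor [8]. Much of the work on this case concerns $d=6$, where Zauner [4] conjectured the value three; see the survey [9], and [10] for a recent upper bound. To our knowledge, four MUBs have not been constructed in any dimension $d\equiv2\pmod4$.

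Orthogonal Latin squares were once in a similar position. The product bound is weakest for twice-odd orders, and Euler conjectured that it is exact there. This was disproved in [11], and the number of squares was shown to tend to infinity in [12]. The present paper answers the counterpart of Euler's question for MUBs: the number of MUBs in twice-odd dimensions is unbounded.

The algebra used here resembles one from space-time coding. Rajan and Rajan [1] adjoin commuting symbols $\delta_1,\dots,\delta_a$ to a Clifford algebra, arrange the required relations inside the enlarged algebra, and only then pass to matrices. The new symbols are diagonalized together by a Hadamard matrix, and the relation $\mathbf A^H\mathbf B+\mathbf B^H\mathbf A=\mathbf 0$ allows different groups of variables to be designed separately. We use a group algebra, which corresponds to the case of one Clifford generator, and let the commuting symbols have any prime order $q$. Adjoining a separate set of symbols for each coefficient of a unitary element allows the coefficients to be subdivided independently. In this way a factor such as $2$ is created inside an algebra of odd dimension.

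Several known ideas are used.

- Placing idempotents on distinct cosets goes back to McFarland [13].
- The elements in Lemma 2 belong to the family behind the sequences of Björck [14] and the conference matrices of Et-Taoui [15].
- Lemma 4 follows Wilson's method [16] of passing from a signed design to a design of prime power index, and then to index one.
- The block construction in Theorem 2 and the bases in Lemma 6 are of the kind used in [6] and [17]. The linear system in Lemma 6 encodes a formula in the manner of Valiant [18].

The contributions of this paper are the following.

- For every prime $q$ and every $m$, a complex weighing matrix of weight $m$ times a power of $q$ is constructed over an elementary abelian $q$-group (Section II).
- Two unbiased bases are constructed in a dimension $mq^r$ such that each of their vectors has its nonzero entries equal in modulus, and a power of $q$ in number (Section III).
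- For every prime $q$ and every $k$, it is proved that $\mu(d)\ge k$ for all multiples $d$ of a suitable power of $q$. For fixed $m$ and $q$ and all large $d=mq^r$, it is proved that $\mu(d)\ge2^{\frac13(\log_2d)^{1/3}}$. For example, $\mu(2\cdot3^r)\to\infty$ (Section IV).

Apart from textbook facts, the only results quoted in the proofs are those in (1).

### A. Notation

Bold letters stand for vectors and matrices. The symbols $(\cdot)^*$, $(\cdot)^T$ and $(\cdot)^H$ mean conjugate, transpose and conjugate transpose. We write $i=\sqrt{-1}$ and $[n]=\{1,\dots,n\}$. The identity matrix is $\mathbf I$, the all-one matrix is $\mathbf J$, the all-one vector is $\mathbf 1$, and $\mathbf e_x$ is a standard basis vector. A matrix is *flat* if all its entries have the same modulus. Thus the columns of unitary matrices $\mathbf U$ and $\mathbf V$ form unbiased bases exactly when $\mathbf U^H\mathbf V$ is flat. A *rearrangement* of a matrix is obtained by permuting its rows and, independently, its columns. A prime $q$ is fixed throughout, and a *group* is a finite vector space over $\mathbb F_q$.

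## II. Unitary Elements of Prescribed Weight

This section provides the algebraic ingredient. The algebra and a notion of weight are introduced in Subsection II-A. A substitution rule is proved in Subsection II-B, and it is used in Subsection II-C to obtain every weight up to a power of $q$.

### A. The algebra

For a group $G$, the algebra $\mathbb C[G]$ has basis $\{\delta^x:x\in G\}$, with $\delta^x\delta^y=\delta^{x+y}$. For $q=2$ and $|G|=L$, it is the extended Clifford algebra $\mathbb A_1^L$ of [1], whose Clifford generator is $i$. For $f=\sum_xf(x)\delta^x$, put $f^H=\sum_xf(x)^*\delta^{-x}$.

The characters of $G$ form a group $\widehat G$. For $\chi\in\widehat G$, let

$$\hat f(\chi)=\sum_xf(x)\chi(x),\qquad E_\chi=\frac1{|G|}\sum_x\chi(x)^*\delta^x .$$

The $E_\chi$ are orthogonal Hermitian idempotents with sum $1$, and $f=\sum_\chi\hat f(\chi)E_\chi$. Hence $f$ is *unitary*, that is, $f^Hf=1$, if and only if $|\hat f(\chi)|=1$ for all $\chi$. In that case $\sum_x|f(x)|^2=1$.

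**Definition 1.** The *profile* of a unitary element $f$ is the probability vector $(|f(x)|^2)_{x\in G}$. The element has *weight* $w$ if all nonzero entries of its profile equal $1/w$. A positive integer $c$ is *attainable* if some $\mathbb C[G]$ contains a unitary element of weight $cq^j$ for some $j\ge0$.

**Example 1.** The element $1$ has weight $1$. A unitary element of weight $q$ in $\mathbb C[\mathbb F_q]$ is $(1+i\delta)/\sqrt2$ for $q=2$. For odd $q$ one can take $q^{-1/2}\sum_x\omega^{x^2}\delta^x$, where $\omega=e^{2\pi i/q}$.

Weights multiply under tensor products and are unchanged when the group is enlarged. By Example 1, finitely many attainable numbers can therefore be realized with a common group $G$ and a common exponent $j$.

### B. Substitution

**Lemma 1.** Let $f\in\mathbb C[K]$ be unitary with profile $(c_x/C)_{x\in K}$, where each $c_x$ is zero or attainable and $C=\sum_xc_x$. Then $C$ is attainable.

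*Proof.* Choose $G$, $j$ and unitary elements $g_x\in\mathbb C[G]$ such that $g_x$ has weight $c_xq^j$ whenever $c_x\ne0$. Put $g_x=1$ if $c_x=0$.

Let $L=K\times(K\otimes_{\mathbb F_q}\widehat G)^K$. For $\chi=(\chi_y)_{y\in K}\in\widehat G^K$, define

$$p_\chi:K\to L,\qquad p_\chi(x)=\Big(x,\ \big((x-y)\otimes\chi_y\big)_{y\in K}\Big).$$

This map is affine and injective, so $f_\chi=\sum_xf(x)\delta^{p_\chi(x)}$ is unitary in $\mathbb C[L]$. Consider

$$F=\sum_{\chi\in\widehat G^K}\Big(\bigotimes_{y\in K}\hat g_y(\chi_y)E_{\chi_y}\Big)\otimes f_\chi\ \in\ \mathbb C[G^K\times L].$$

The elements $\bigotimes_yE_{\chi_y}$ are orthogonal Hermitian idempotents with sum $1$, and $|\hat g_y(\chi_y)|=1$. Hence $F$ is unitary.

We have $p_\chi(x)=p_{\chi'}(x')$ exactly when $x=x'$ and $\chi_y=\chi'_y$ for all $y\ne x$. The terms of $F$ lying over a given point $p_\chi(x)$ of $L$ are thus obtained by varying $\chi_x$ alone. Their sum is

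$$f(x)\;g_x\otimes\bigotimes_{y\ne x}\hat g_y(\chi_y)E_{\chi_y},$$

with $g_x$ in the tensor factor indexed by $x$. This vanishes if $c_x=0$. Otherwise each of its nonzero coefficients has squared modulus

$$\frac{c_x}{C}\cdot\frac1{c_xq^j}\cdot|G|^{-2(|K|-1)},$$

which does not depend on $x$. So $F$ has weight $Cq^j|G|^{2(|K|-1)}$. ∎

### C. Every positive integer is attainable

Two families of profiles are needed for odd $q$. The first contains a profile with a zero entry. The second fills a neighbourhood of the uniform profile.

**Lemma 2.** Let $q$ be odd and $Q=q^2$. For every $\rho\in[0,1]$ there is a unitary element of $\mathbb C[\mathbb F_Q]$ whose profile is $\rho$ at $0$ and $(1-\rho)/(Q-1)$ elsewhere.

*Proof.* Let $\psi$ be a nontrivial additive character of $\mathbb F_Q$, and let $E_\xi$ be the idempotent of the character $x\mapsto\psi(\xi x)$. Let $\eta$ be the quadratic character, with $\eta(0)=0$, and put $S=\sum_\xi\eta(\xi)E_\xi$. Then $S^H=S$ and $S^2=1-E_0$. Any two of the elements $E_0$, $1-E_0$ and $iS$ satisfy $a^Hb+b^Ha=0$. It follows that

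$$f=E_0+(\cos t)(1-E_0)+(\sin t)\,iS$$

is unitary for every real $t$. Its coefficients are

$$f(0)=\frac{1+(Q-1)\cos t}{Q},\qquad f(x)=\frac{1-\cos t+i\,\eta(x)\Gamma\sin t}{Q}\quad(x\ne0),$$

where $\Gamma=\sum_\xi\eta(\xi)\psi(-\xi)$. Since $Q\equiv1\pmod4$, we have $\eta(-1)=1$, and $\Gamma$ is real. So $|f(x)|$ is the same for all $x\ne0$. As $t$ varies, $f(0)$ takes every value in $[0,1]$. ∎

**Lemma 3.** Let $q$ be odd. Every probability vector on $\mathbb F_q$ that is sufficiently close to the uniform one is the profile of a unitary element of $\mathbb C[\mathbb F_q]$.

*Proof.* For real numbers $\theta=(\theta_\xi)_{\xi\in\mathbb F_q}$, the coefficients

$$f_\theta(x)=\frac1q\sum_\xi e^{i\theta_\xi}\,\omega^{\xi^2-2x\xi}$$

define a unitary element. Put $\Gamma=\sum_y\omega^{y^2}$, so that $|\Gamma|^2=q$. Then $f_0(x)=\Gamma\omega^{-x^2}/q$, and the profile of $f_0$ is uniform. At $\theta=0$,

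$$\frac{\partial|f_\theta(x)|^2}{\partial\theta_\xi}=\frac{i}{q^2}\Big(\Gamma^*\omega^{(\xi-x)^2}-\Gamma\,\omega^{-(\xi-x)^2}\Big).$$

This matrix is circulant. Completing the square shows that its eigenvalue on the vector $(\omega^{2a\xi})_\xi$ is

$$\frac iq\big(\omega^{-a^2}-\omega^{a^2}\big)=\frac2q\sin\frac{2\pi a^2}{q},$$

which is nonzero for every $a\ne0$ in $\mathbb F_q$. The derivative therefore has rank $q-1$. The profile lies in an affine hyperplane of dimension $q-1$, so the submersion theorem gives the claim. ∎

**Theorem 1.** For every prime $q$, every positive integer $m$ is attainable.

*Proof.* For $q=2$, the unitary elements $\cos t+i\delta\sin t$ realize every profile on two points. By Lemma 1, a sum of two attainable numbers is attainable, and the theorem follows.

Let $q$ be odd and put $R=q^2-1$. By Lemmas 1 and 2, if $c$ is zero or attainable, then $c+R$ is attainable. So all positive integers congruent to $0$ or $1$ modulo $R$ are attainable.

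For an integer $\kappa\ge1$, let $P(\kappa)$ be the statement that $Ra+b$ is attainable for all large $a$ and all $0\le b\le\kappa$. We have just proved $P(1)$. Assume $P(\kappa)$, and let $C=Ra+b$ with $0\le b\le q\kappa$. Split each of $a$ and $b$ as evenly as possible into $q$ nonnegative integers $a_x$ and $b_x$, and put $c_x=Ra_x+b_x$. Then $b_x\le\kappa$, and the $c_x$ differ from one another by at most $R+1$. For large $a$, each $c_x$ is attainable and $(c_x/C)$ is a profile by Lemma 3. Lemma 1 now gives $P(q\kappa)$.

Thus $P(q^2)$ holds, and every large integer is attainable. In particular $mq^j$ is attainable for large $j$. By Definition 1, so is $m$. ∎

**Example 2.** Let $q=3$ and $m=2$. Lemmas 1 and 2 show that $8$ and $16$ are attainable. The element

$$\frac1{\sqrt{18}}\Big(\frac{-1+3i\sqrt7}{2}+\delta+\delta^2\Big)\in\mathbb C[\mathbb F_3]$$

is unitary with profile $(16,1,1)/18$. Hence $18=2\cdot3^2$ is attainable, and so is $2$.

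## III. Unbiased Pairs of Transversal Matrices

In this section, $m\ge2$ is coprime to $q$. The matrix representing an element of weight $mq^j$ has zero entries. Subsection III-A shows that copies of its support can tile a square. Subsection III-B turns this tiling into a pair of unbiased bases.

### A. Partitioning the all-one matrix

**Lemma 4.** Let $\mathbf B$ be a $0/1$ matrix whose order $n_0$ is a power of $q$, with $w=mq^j$ ones in every row and column. Then there are $m'=mq^b$ and a power $T$ of $q$ such that the all-one matrix of order $m'n_0$ is a sum of $T$ rearrangements of $\mathbf I_{m'}\otimes\mathbf B$.

*Proof.* Put $\mathbf M=\mathbf I_m\otimes\mathbf B$ and $v=mn_0$.

*Step 1: a signed cover.* Since $w\ne n_0$, the matrix $\mathbf B$ has a zero entry. Choose a one of $\mathbf M$ at $(x,y)$ in the first diagonal block, and a zero at $(x',y')$ in the second diagonal block. Let $\mathbf P$ and $\mathbf Q$ be the matrices of the transpositions $(x\,x')$ and $(y\,y')$. Then

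$$(\mathbf I-\mathbf P)\mathbf M(\mathbf I-\mathbf Q)=(\mathbf e_x-\mathbf e_{x'})(\mathbf e_y-\mathbf e_{y'})^T.$$

The left side is a signed sum of four rearrangements of $\mathbf M$, whose signs add up to zero. The rearrangements of the right side generate all integer matrices with zero row and column sums. One such matrix is $q^j\mathbf J-n_0\mathbf M$. Hence $q^j\mathbf J$ is a signed sum of rearrangements of $\mathbf M$, whose signs add up to $n_0$.

*Step 2: a positive cover.* The $v$ cyclic row shifts of any rearrangement of $\mathbf M$ add up to $w\mathbf J$. Adding one such family for each negative term cancels all negative terms, and further families may be added freely. So for every large $t\equiv n_0\pmod v$ there are rearrangements $\mathbf M_1,\dots,\mathbf M_t$ with

$$\mathbf M_1+\dots+\mathbf M_t=\lambda\mathbf J,\qquad\lambda=tw/v.$$

Take $t=n_0q^e$, with $e$ large and $q^e\equiv1\pmod m$. Then $t$ and $\lambda=q^{e+j}$ are powers of $q$.

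*Step 3: a partition.* Let $V=\mathbb Z_\lambda^v$ and $V_0=\{\mathbf z\in V:\mathbf z(1)=0\}$. For each position $(x,y)$ there are $\lambda$ indices $\nu$ with $\mathbf M_\nu(x,y)=1$. Label them bijectively by $\mathbb Z_\lambda$, and call the label $\mathbf a_{\nu,x}(y)$. Set $\mathbf a_{\nu,x}(y)=0$ for the other $\nu$. This defines vectors $\mathbf a_{\nu,x}\in V$.

For $\nu\in[t]$ and $\mathbf z\in V_0$, let $\mathbf M_{\nu,\mathbf z}$ be the $0/1$ matrix indexed by $[v]\times V$ with ones at the positions

$$\big((x,\ \mathbf u+\mathbf a_{\nu,x}),\ (y,\ \mathbf u+\mathbf z-\mathbf z(y)\mathbf 1)\big),\qquad\mathbf M_\nu(x,y)=1,\quad\mathbf u\in V.$$

It is a rearrangement of $\mathbf M_\nu\otimes\mathbf I_{|V|}$, and hence of $\mathbf I_{m'}\otimes\mathbf B$ with $m'=m\lambda^v$. It covers the position $((x,\mathbf u_1),(y,\mathbf u_2))$ exactly when

$$\mathbf M_\nu(x,y)=1\quad\text{and}\quad\mathbf z-\mathbf z(y)\mathbf 1=\mathbf a_{\nu,x}-\mathbf u_1+\mathbf u_2 .$$

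Coordinate $y$ of this equation prescribes the label $\mathbf a_{\nu,x}(y)$, and so determines a unique $\nu$. The map $\mathbf z\mapsto\mathbf z-\mathbf z(y)\mathbf 1$ is a bijection from $V_0$ onto the vectors that vanish at $y$. So there is then a unique $\mathbf z$. The $T=t\lambda^{v-1}$ matrices $\mathbf M_{\nu,\mathbf z}$ therefore add up to $\mathbf J$. ∎

### B. Construction of the pair

**Definition 2.** A unitary matrix with rows indexed by $[m']\times X$, where $|X|=n$, is *$(m',n)$-transversal* if the following holds. In each column, and for each $x\in X$, exactly one of the rows $(s,x)$, $s\in[m']$, has a nonzero entry, and this entry has modulus $n^{-1/2}$.

**Theorem 2.** There are $m'=mq^b$ and $n_1$ such that, for every power $n\ge n_1$ of $q$, there are $(m',n)$-transversal matrices $\mathbf A_0,\mathbf A_1$ with $\mathbf A_0^H\mathbf A_1$ flat.

*Proof.* By Theorem 1, take a unitary $g\in\mathbb C[G]$ of weight $w=mq^j$, and put $n_0=|G|$. Define flat unitary matrices, indexed by $\widehat G\times G$, by

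$$\mathbf F_0(\chi,x)=n_0^{-1/2}\chi(x),\qquad\mathbf F_1(\chi,x)=n_0^{-1/2}\hat g(\chi)\chi(x).\tag{2}$$

The matrix $\mathbf W=\mathbf F_0^H\mathbf F_1$ has entries $\mathbf W(x,y)=g(x-y)$. Apply Lemma 4 to its support. This gives $m'$, $T$ and permutation matrices $\mathbf P_{0,\tau},\mathbf P_{1,\tau}$, $\tau\in[T]$, such that each position is nonzero in exactly one of the matrices

$$\mathbf W_\tau=\mathbf P_{0,\tau}^T(\mathbf I_{m'}\otimes\mathbf W)\mathbf P_{1,\tau}.$$

Let $\mathbf D$ be the unitary Fourier matrix of order $T$, and for $\epsilon\in\{0,1\}$ set

$$\mathbf A_\epsilon=\Big(\bigoplus_{\tau=1}^T(\mathbf I_{m'}\otimes\mathbf F_\epsilon)\mathbf P_{\epsilon,\tau}\Big)(\mathbf D\otimes\mathbf I_{m'n_0}).$$

This matrix is unitary, with rows indexed by $(\tau,s,\chi)\in[T]\times[m']\times\widehat G$. In a given column, each pair $(\tau,\chi)$ has a nonzero entry for exactly one $s$, and its modulus is $(Tn_0)^{-1/2}$. So $\mathbf A_\epsilon$ is $(m',n_1)$-transversal, with $X=[T]\times\widehat G$ and $n_1=Tn_0$.

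An entry of $\mathbf A_0^H\mathbf A_1$ has the form

$$\sum_\tau\mathbf D(\tau,\tau')^*\,\mathbf W_\tau(x,y)\,\mathbf D(\tau,\tau'').$$

Exactly one term is nonzero, and its modulus is $1/(T\sqrt w)$. So the product is flat.

Finally, (2) applied to the element of weight $q$ in Example 1 gives two flat unitary matrices of order $q$ for which $\mathbf F_0^H\mathbf F_1$ is also flat. Tensoring $\mathbf A_0$ and $\mathbf A_1$ with them multiplies $n$ by $q$ and preserves both properties. ∎

**Remark 1.** The factor $m$ appears in the moduli of the entries of $\mathbf A_0^H\mathbf A_1$, but not in those of $\mathbf A_0$ or $\mathbf A_1$. Many copies of the pair can therefore share one space $\mathbb C^{m'}$, as long as any two of the final bases meet the product $\mathbf A_0^H\mathbf A_1$ exactly once.

## IV. From Two Bases to Many

In Subsection IV-A, the pair of Theorem 2 is composed along a binary tree. This gives $2^h$ bases whose inner products vanish in a controlled pattern. Subsection IV-B constructs auxiliary bases that remove these zeros, and the main results are proved in Subsection IV-C.

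Let $m$, $m'$ and $n_1$ be as in Section III, and fix $h\ge1$. Choose a finite field $\mathbb F_0$ of characteristic $q$ with $|\mathbb F_0|>2^h$ and $n=|\mathbb F_0|^2\ge n_1$. Let $\mathbb F$ be its quadratic extension. Take $\mathbf A_0,\mathbf A_1$ from Theorem 2, identify $X$ with $\mathbb F$, and index the columns also by $[m']\times\mathbb F$ in any way. The bases will be indexed by words $\alpha\in\{0,1\}^h$. Choose distinct nonzero elements $t_\alpha\in\mathbb F_0$.

### A. Composition along a tree

**Lemma 5.** There are unitary matrices $\mathbf U_\alpha$ of order $m'n^{2h}$, with columns indexed by $(s,\mathbf c)\in[m']\times\mathbb F^{2h}$, that have the following property. If $\alpha$ and $\beta$ first differ in position $l$, then

$$\big|(\mathbf U_\alpha^H\mathbf U_\beta)\big((s,\mathbf c),(s',\mathbf c')\big)\big|^2=\begin{cases}\dfrac{n^{2l-1}}{m'n^{2h}}&\text{if }c_p=c'_p\text{ for all }p\le2l-1,\\[2mm]0&\text{otherwise.}\end{cases}$$

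*Proof.* For $a\in\mathbb F$ and $\epsilon\in\{0,1\}$, define a matrix indexed by $[m']\times\mathbb F^2$ by

$$\mathbf A_{\epsilon,a}\big((s,x,y),(s',c_1,c_2)\big)=\begin{cases}\mathbf A_\epsilon\big((s,x),(s',c_2)\big)&\text{if }y=ax+c_1,\\0&\text{otherwise.}\end{cases}$$

It is a rearrangement of $\mathbf A_\epsilon\otimes\mathbf I_n$, and hence is unitary. For an $m'\times m'$ matrix $\mathbf Y$, consider the $m'\times m'$ block of

$$\mathbf A_{\epsilon,a}^H(\mathbf Y\otimes\mathbf I_{n^2})\mathbf A_{\epsilon',a'}$$

with row label $(c_1,c_2)$ and column label $(c_1',c_2')$. Three cases are needed.

1. Let $\mathbf Y=\mathbf I$, $a=a'$ and $\epsilon=\epsilon'$. The block is $\mathbf I$ if the labels are equal, and zero otherwise.
2. Let $\mathbf Y=\mathbf I$, $a=a'$ and $\epsilon\ne\epsilon'$. The block is zero if $c_1\ne c_1'$. Otherwise it is a block of $\mathbf A_\epsilon^H\mathbf A_{\epsilon'}$, so all its entries have squared modulus $1/(m'n)$.
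3. Let $a\ne a'$, and let all entries of $\mathbf Y$ have modulus $\rho$. The lines $y=ax+c_1$ and $y=a'x+c_1'$ meet in one point. By transversality, each of the two columns involved has exactly one nonzero entry over that point. So every entry of the block is a single product, of modulus $\rho/n$.

Now work in $\mathbb C^{m'}\otimes(\mathbb C^{\mathbb F^2})^{\otimes h}$. Let $\mathbf V_{\alpha,j}$ act as $\mathbf A_{\epsilon,a}$ on $\mathbb C^{m'}$ and the $j$-th copy of $\mathbb C^{\mathbb F^2}$, where

$$\epsilon=\alpha_j,\qquad a=t_{(\alpha_1,\dots,\alpha_{j-1},0,\dots,0)},$$

and as the identity on the other copies. The $j$-th copy carries the column labels $c_{2j-1},c_{2j}$. Put $\mathbf U_\alpha=\mathbf V_{\alpha,1}\cdots\mathbf V_{\alpha,h}$, and evaluate

$$\mathbf U_\alpha^H\mathbf U_\beta=\mathbf V_{\alpha,h}^H\cdots\mathbf V_{\alpha,1}^H\mathbf V_{\beta,1}\cdots\mathbf V_{\beta,h}$$

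block by block, from the middle outwards. A zero block stays zero. For nonzero blocks, Case 1 applies when $j<l$, Case 2 when $j=l$, and Case 3 when $j>l$. This gives the stated support. The nonzero entries have squared modulus $(m'n)^{-1}n^{-2(h-l)}$, as claimed. ∎

### B. Bases that detect a common prefix

**Lemma 6.** Let $0\le\ell\le h$ and $D_\ell=n^{8\ell+1}$. There are orthonormal bases $\mathcal S_\alpha$ of $\mathbb C^{D_\ell}$, and mutually orthogonal projections $\mathbf\Pi_b$, $b\in\mathbb F$, with sum $\mathbf I$, such that the following hold for $\alpha\ne\beta$, $\mathbf u\in\mathcal S_\alpha$ and $\mathbf u'\in\mathcal S_\beta$.

1. If $\alpha$ and $\beta$ agree in their first $\ell$ positions, then $|\mathbf u^H\mathbf\Pi_b\mathbf u'|^2=1/(nD_\ell)$ for every $b$.
2. Otherwise $\mathbf u^H\mathbf\Pi_b\mathbf u'$ is nonzero for exactly one $b$, and its squared modulus is then $1/D_\ell$.

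*Proof.* For $j\le\ell$, put

$$\mathbf R_{\alpha,j}=\begin{bmatrix}t_\alpha&0\\0&t_\alpha^{-1}\end{bmatrix}\ \text{ if }\alpha_j=0,\qquad\mathbf R_{\alpha,j}=\begin{bmatrix}0&t_\alpha\\t_\alpha^{-1}&0\end{bmatrix}\ \text{ if }\alpha_j=1.$$

For $\alpha\ne\beta$, direct calculation gives

$$\det(\mathbf R_{\alpha,j}-\mathbf R_{\beta,j})=\begin{cases}\pm(t_\alpha-t_\beta)^2/(t_\alpha t_\beta)\ne0&\text{if }\alpha_j=\beta_j,\\0&\text{if }\alpha_j\ne\beta_j.\end{cases}\tag{3}$$

Let $\mathbf x\in\mathbb F^{4\ell+1}$ have coordinates $x_0$ and $x_{j1},\dots,x_{j4}$ for $j\in[\ell]$. Define linear forms $\sigma_0=x_0$ and $\sigma_j=x_{j2}-x_{j4}$. Let $L_\alpha:\mathbb F^{4\ell+1}\to\mathbb F^{4\ell}$ be the linear map which has, for each $j$, the four components

$$t_\alpha x_{j1}-r_{11}\sigma_{j-1},\qquad t_\alpha x_{j2}-r_{22}x_{j1},\qquad t_\alpha x_{j3}-r_{12}\sigma_{j-1},\qquad t_\alpha x_{j4}-r_{21}x_{j3},$$

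where $r_{11},r_{12},r_{21},r_{22}$ are the entries of $\mathbf R_{\alpha,j}$.

Once $x_0$ is fixed, $L_\alpha-L_\beta$ is triangular in the other variables, with diagonal entries $t_\alpha-t_\beta\ne0$. So every fibre of $L_\alpha-L_\beta$ is an affine line parametrized by $x_0$. On the kernel, successive substitution gives

$$\sigma_j=\frac{\det(\mathbf R_{\alpha,j}-\mathbf R_{\beta,j})}{(t_\alpha-t_\beta)^2}\,\sigma_{j-1}.$$

By (3), $\sigma_\ell$ maps each fibre bijectively onto $\mathbb F$ if the first $\ell$ positions agree. Otherwise it is constant on each fibre.

Write $x_0=(x',x'')$ in a basis of $\mathbb F$ over $\mathbb F_0$, and let $\psi$ be a nontrivial additive character of $\mathbb F_0$. Index the coordinates of $\mathbb C^{D_\ell}$ by $(\mathbf x,\mathbf z)\in\mathbb F^{4\ell+1}\times\mathbb F^{4\ell}$. For $\mathbf y\in\mathbb F^{4\ell}$ and an additive character $\chi$ of $\mathbb F^{4\ell+1}$, put

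$$\mathbf u(\mathbf x,\mathbf z)=\begin{cases}n^{-(4\ell+1)/2}\,\psi(t_\alpha x'x'')\,\chi(\mathbf x)&\text{if }\mathbf z=L_\alpha\mathbf x+\mathbf y,\\0&\text{otherwise.}\end{cases}$$

Different $\mathbf y$ give disjoint supports, and different $\chi$ give orthogonal vectors. So these vectors form an orthonormal basis $\mathcal S_\alpha$. Let $\mathbf\Pi_b$ be the projection onto the coordinates with $\sigma_\ell(\mathbf x)=b$.

The supports of $\mathbf u$ and $\mathbf u'$ meet in $n$ points, which correspond to one fibre of $L_\alpha-L_\beta$. Each point contributes a term of squared modulus $n^{-8\ell-2}=1/(nD_\ell)$.

In the first case each $\mathbf\Pi_b$ keeps exactly one term, which proves the claim. In the second case a single $\mathbf\Pi_b$ keeps all the terms. Up to a factor of modulus $n^{-4\ell-1}$, their sum is

$$\sum_{x',x''\in\mathbb F_0}\psi\big((t_\beta-t_\alpha)x'x''+a'x'+a''x''\big)$$

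for some $a',a''\in\mathbb F_0$. Summing over $x''$ leaves one value of $x'$, so this sum has modulus $|\mathbb F_0|=\sqrt n$. The squared modulus of the inner product is therefore $1/D_\ell$. ∎

### C. The number of mutually unbiased bases

**Theorem 3.** There are $2^h$ MUBs in dimension $d_h=m'n^{8h^2+4h}$.

*Proof.* For $p\in[2h]$, apply Lemma 6 with $\ell=\lfloor p/2\rfloor$. Denote the resulting bases and projections by $\mathcal S^{(p)}_\alpha$ and $\mathbf\Pi^{(p)}_b$. Since $\sum_p\lfloor p/2\rfloor=h^2$,

$$m'n^{2h}\prod_{p=1}^{2h}D_{\lfloor p/2\rfloor}=d_h .$$

Let $\mathcal B_\alpha$ consist of the vectors

$$\sum_{\mathbf b\in\mathbb F^{2h}}\mathbf U_\alpha\mathbf e_{(s,\,\mathbf c+t_\alpha\mathbf b)}\otimes\bigotimes_{p=1}^{2h}\mathbf\Pi^{(p)}_{b_p}\mathbf u_p,\qquad s\in[m'],\quad\mathbf c\in\mathbb F^{2h},\quad\mathbf u_p\in\mathcal S^{(p)}_\alpha .$$

These are the images of the orthonormal basis $\mathbf e_{(s,\mathbf c)}\otimes\bigotimes_p\mathbf u_p$ under a unitary map. Indeed, on the range of each projection $\mathbf I\otimes\bigotimes_p\mathbf\Pi^{(p)}_{b_p}$, the map translates $\mathbf c$ and then applies $\mathbf U_\alpha$. So $\mathcal B_\alpha$ is an orthonormal basis.

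Let $\alpha$ and $\beta$ first differ in position $l$. The inner product of a vector of $\mathcal B_\alpha$ with a vector of $\mathcal B_\beta$ is

$$\sum_{\mathbf b}(\mathbf U_\alpha^H\mathbf U_\beta)\big((s,\mathbf c+t_\alpha\mathbf b),(s',\mathbf c'+t_\beta\mathbf b)\big)\prod_{p=1}^{2h}\mathbf u_p^H\mathbf\Pi^{(p)}_{b_p}\mathbf u_p' .\tag{4}$$

The two words agree in their first $\lfloor p/2\rfloor$ positions exactly when $p\le2l-1$.

- For $p\le2l-1$, Lemma 5 requires $c_p+t_\alpha b_p=c_p'+t_\beta b_p$, which has a unique solution $b_p$. The corresponding factor of the product is given by part 1 of Lemma 6.
- For $p\ge2l$, Lemma 5 imposes no condition, and part 2 of Lemma 6 selects a unique $b_p$.

Thus (4) has exactly one nonzero term. Its squared modulus is

$$\frac{n^{2l-1}}{m'n^{2h}}\cdot\frac1{n^{2l-1}\prod_pD_{\lfloor p/2\rfloor}}=\frac1{d_h}.\qquad∎$$

**Example 3.** Take $q=3$, $m=2$ and $h=2$. Theorem 3 gives four MUBs in dimension $m'n^{40}$, which is twice a power of $3$.

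**Theorem 4.** Let $q$ be a prime.

1. For every positive integer $m$ and all sufficiently large $r$, the dimension $d=mq^r$ satisfies
$$\mu(d)\ge2^{\frac13(\log_2d)^{1/3}}.$$
2. For every $k$ there is an $r$, depending only on $q$ and $k$, such that $\mu(d)\ge k$ for every positive multiple $d$ of $q^r$.

*Proof.* For part 1, we may absorb the factors $q$ of $m$ into $q^r$. The case $m=1$ follows from (1), so assume that $m\ge2$ is coprime to $q$.

Put $h=\lceil\frac13(\log_2d)^{1/3}\rceil$, and choose $\mathbb F_0$ with $2^h<|\mathbb F_0|\le q2^h$. The numbers $m'$ and $n_1$ depend only on $m$ and $q$. So Theorem 3 applies for large $r$, and as $r\to\infty$,

$$\log_2d_h=(16+o(1))h^3=\Big(\frac{16}{27}+o(1)\Big)\log_2d .$$

Both $d$ and $d_h$ are $m$ times a power of $q$. Hence, for large $r$, the quotient $d/d_h$ is a power of $q$ exceeding $2^h$. By (1), $\mu(d)\ge\min\{\mu(d_h),\mu(d/d_h)\}\ge2^h$.

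For part 2, factor $d$ into powers of distinct primes and write $d=q^e\,m\,d'$. Here $m$ collects the prime powers that are coprime to $q$ and smaller than $k$, and $d'$ collects those that are coprime to $q$ and at least $k$. Only finitely many values of $m$ can occur. By part 1, there is an $r$ such that $\mu(mq^e)\ge k$ for all these $m$ and all $e\ge r$. Each prime power in $d'$ admits more than $k$ MUBs, so (1) gives $\mu(d)\ge k$. ∎

**Corollary 1.** For every $k$, every infinite arithmetic progression of positive integers contains an infinite arithmetic progression on which $\mu(d)\ge k$. In particular, a positive proportion of the dimensions $d\equiv2\pmod4$ admit $k$ MUBs.

*Proof.* Choose a prime $q$ not dividing the common difference, and take $r$ from part 2 of Theorem 4. By the Chinese remainder theorem, the terms divisible by $q^r$ form an infinite arithmetic progression. ∎

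## V. Discussion

In this paper, it was shown that no congruence condition on $d$ can bound the number of MUBs in $\mathbb C^d$. The product bound requires every prime power in $d$ to be large, whereas by Theorem 4 a single sufficiently high prime power is enough. The essential step was Theorem 1, in which adjoining commuting symbols of order $q$ produced weights with an arbitrary factor coprime to $q$.

The following questions are not answered here.

1. The dimensions obtained are very large, mainly because of Step 3 of Lemma 4, and the method says nothing about $d=6$ or $d=10$. What is the least $d\equiv2\pmod4$ with $\mu(d)\ge4$?
2. The construction needs a repeated prime factor. Does $\mu(d)\to\infty$ over all $d$, and in particular over $d=2p$ with $p$ prime?
3. Can the exponent $r$ in part 2 of Theorem 4 be chosen independently of $q$?
4. Can the bound in part 1 of Theorem 4 be improved to a fixed power of $d$, as is possible in square dimensions [6]?
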